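\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\Avg}{\operatorname*{Avg}}
\newcommand{\nt}{\mathrm{nontriv.}}

\title{Average ranks on elliptic surfaces with full monodromy.}
\author{Claude}
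\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\renewcommand{\abstractname}{Abstract.}
\begin{abstract}
Fix $A\in\Q^\times$. We prove that the $2$-Selmer groups of the curves $y^2=x^3+Ax+t$, with $t\in\Q$ ordered by height, have average size at most $3$. In particular the average rank is at most $\frac32$. To our knowledge these are the first elliptic surfaces with monodromy group $\SL_2(\Z)$ whose fibres are shown unconditionally to have bounded average rank.

The Selmer elements are orbits of binary quartic forms on an affine quadric, and Bhargava's averaging method leads to boxes that typically hold only boundedly many of its points. We count these points using the equidistribution of $\PGL_2$-periods in $\SO_5$, and we control the cusp by counting cubic rings.
\end{abstract}

\section{Introduction.}

Little is known unconditionally about the ranks of the fibres of an elliptic surface over $\PP^1_\Q$. Silverman \cite{Sil85} conjectured that almost every fibre, when the parameter is ordered by height, has rank at most one more than the generic rank. Yet even the boundedness of the average rank is known in general only under the Riemann hypothesis and the Birch and Swinnerton-Dyer conjecture for the fibres \cite{FP,Mic}.

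The unconditional bounds that we know of all depend on the monodromy being small.\footnote{The families of Bhargava--Shankar \cite{BS}, Bhargava--Ho \cite{BH} and Shankar--Siad--Swaminathan \cite{SSS} are of a different kind, and are much denser than ours. We will have $\asymp X^2$ curves of naive height $\ll X^{12}$, out of $\asymp X^{10}$ curves of that height in all.} Either the surface is isotrivial, as in \cite{HB,Smi,Ruth,BES,ABS,KPS}, or its $\ell$-torsion is a constant Galois module for some prime $\ell$, as in the recent work of Koymans--Smith \cite{KS}.

In this paper we bound the average rank for a class of surfaces whose monodromy is as large as possible.

\subsection{Main theorem.}

Let $H_0(r/s):=\max(|r|,|s|)$ for coprime integers $r,s$. Singular fibres are omitted from all sums and averages.

\begin{thm}\label{main}
Let $A\in\Q^\times$ and $E_t:y^2=x^3+Ax+t$. Let $\sigma\in\GL_2(\Q)$ and $H(t):=H_0(\sigma\cdot t)$. Then:
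$$\limsup_{X\to\infty}\ \Avg_{t\in\Q:\,H(t)\le X}\#\Sel_2(E_t/\Q)\le3.$$
Consequently the limit superior of the average rank of $E_t(\Q)$ is at most $\frac32$.
\end{thm}

The last sentence follows from $2r\le 2^r$. The surface has two fibres of type $\mathrm{I}_1$ and one of type $\mathrm{II}^*$. The two vanishing cycles meet once, so the monodromy group is $\SL_2(\Z)$.

A rational elliptic surface has trivial geometric Mordell--Weil group exactly when it has a fibre of type $\mathrm{II}^*$ \cite{OS}, and moving this fibre to infinity gives an equation of the above shape. So the theorem covers every non-isotrivial rational elliptic surface over $\Q$ with trivial geometric Mordell--Weil group, in every coordinate on the base.

The constant $3$ is the one predicted by Poonen--Rains \cite{PR}. We do not prove the matching lower bound, which would require control of the fibres whose discriminant is divisible by the square of a large prime.

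Theorem \ref{main} uses only published results. The following consequence also uses Helfgott's preprint \cite{Hel} on root numbers.

\begin{cor}\label{cor}
The set of $t$ for which $E_t(\Q)$ has rank at most one has lower density at least $\frac12$. The set of $t$ for which $E_t$ has $2^\infty$-Selmer corank exactly one has lower density at least $\frac14$.
\end{cor}

Thus the conclusion of Silverman's conjecture holds for at least half of the fibres. Granting the Selmer converse of the preprint \cite{OAI}, at least a quarter of them have rank exactly one.

\subsection{Main technique.}

Elements of $\Sel_2(E_t/\Q)$ are $\PGL_2(\Q)$-orbits of binary quartic forms $F=ax^4+bx^3y+cx^2y^2+dxy^3+ey^4$ with $J(F)=-27t$ that lie on the quadric
$$I(F):=12ae-3bd+c^2=-3A.$$
Suppose that $t$ has denominator $s\asymp X$. Rather than clear denominators, we look for $F$ in the lattice $L_s$ given by
$$a\in s\Z,\qquad b,c,d\in\Z,\qquad e\in s^{-1}\Z.$$
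This lattice is preserved by a subgroup $\Gamma_s\subseteq\SL_2(\Z)$ of index about $s$. Up to weights, Bhargava's averaging method expresses the number of nonzero Selmer elements belonging to the denominator $s$ as
$$\int_{\Gamma_s\backslash\SL_2(\R)}\#\{F\in h^{-1}L_s \text{ nontrivial}: I(F)=-3A,\ \|F\|\ll1\}\,dh.$$

When $t$ is an integer and $A=0$, the box containing $F$ grows, and Ruth \cite{Ruth} and Alp\"oge \cite{Alp} evaluate the integrand by the circle method. Our box does not grow, so there is no asymptotic for the integrand.

What saves us is that $L_s$ is isometric to $\Z^5$ for the form $I$. The lattices $h^{-1}L_s$ therefore make up a closed $\SL_2(\R)$-orbit in a single homogeneous space of $\SO(3,2)$, and this orbit equidistributes as $s\to\infty$ by a theorem of Einsiedler--Margulis--Mohammadi--Venkatesh \cite{EMMV}. Siegel's mean value formula then gives the average of the integrand.

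The integrand is unbounded, so we must also show that no mass escapes. As in \cite{Alp}, we divide the domain into a bulk, where an asymptotic with a power saving is available, and a tail polynomially high in the cusp, where a bound that loses $s^\eps$ is enough. In our setting a lattice high in the cusp contains an isotropic plane of small covolume. Under the isogeny $\mathrm{Sp}_4\to\SO_5$ such a plane is a short binary \emph{cubic} form. If its discriminant is nonzero, it is a small multiple of $s$, and the Davenport--Heilbronn bound shows that this is rare on average over $s$. Forms of discriminant zero come from the cusps of $\Gamma_s$ and are treated directly.\footnote{Some further debts. Dynamical point counts on a fixed variety were combined with Bhargava's method in \cite{SSS}. The use of equidistribution of periods to find points on quadrics goes back to Ellenberg--Venkatesh \cite{EV}, and the control of Siegel transforms by covolumes of sublattices to Eskin--Margulis--Mozes \cite{EMM}. Our adelic bookkeeping is close to Poonen's \cite{Poo}.}

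\section{Bhargava's counting method on the quadric.}\label{setup}

Implied constants may depend on $A$, $\sigma$ and $\eps$. We write $\varphi$ for Euler's function, $\omega(s)$ for the number of primes dividing $s$, and $\psi(s):=s\prod_{p\mid s}(1+p^{-1})$.

\subsection{Orbits.}

Let $V$ be the space of binary quartic forms, with invariants $I$ as above and
$$J(F):=72ace+9bcd-27ad^2-27b^2e-2c^3.$$
The group $G:=\PGL_2$ acts by $(gF)(x,y):=(\det g)^{-2}F((x,y)g)$ and preserves $I$ and $J$. Thus $G\subseteq\SO_V$, where $\SO_V$ is the (split) special orthogonal group of $I$.

Let $\langle F,F'\rangle:=I(F+F')-I(F)-I(F')$. Since $\langle F,y^4\rangle=12a$, for any nonzero linear form $\ell$ we have
\begin{equation}\label{root}
\langle F,\ell^4\rangle=0\iff \ell\mid F.
\end{equation}
Call $F\in V(\Q)$ \emph{nontrivial} if it has no rational linear factor.

Let $Y:=\{I=-3A\}\subseteq V$ and $t(F):=-J(F)/27$. Let $Y_t$ be the fibre of $Y$ over $t$, and let $Y^\circ$ be the union of the $Y_t$ with $4A^3+27t^2\ne0$. A form is \emph{soluble} over $k$ if $z^2=F(x,y)$ has a nonzero solution in $k$. We use the following parametrization of Birch and Swinnerton-Dyer, as stated in \cite[\S3.1]{BS}.

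For a field $k\supseteq\Q$ and $E_t$ nonsingular, the stabilizer in $G(k)$ of any $F\in Y_t(k)$ is isomorphic to $E_t(k)[2]$. The soluble $G(k)$-orbits in $Y_t(k)$ correspond bijectively to $E_t(k)/2E_t(k)$, via
$$0\mapsto F_t:=x^3y+Axy^3+ty^4,\qquad (x_0,y_0)\mapsto\tfrac14\left(x^4-6x_0x^2y^2+8y_0xy^3-(3x_0^2+4A)y^4\right).$$
The everywhere locally soluble $G(\Q)$-orbits in $Y_t(\Q)$ correspond bijectively to $\Sel_2(E_t/\Q)$, compatibly with localization. The nonzero classes correspond to nontrivial forms.

We need three local facts.
\begin{enumerate}
\item[(a)] If $B\subseteq\Q_v$ is compact, then some compact subset of $Y(\Q_v)$ meets every soluble orbit in $Y^\circ(\Q_v)$ with $t\in B$. If $p$ is odd, $A\in\Z_p$ and $B=\Z_p$, then $Y(\Z_p)$ is such a set. Indeed, a point with $|x_0|_v$ large is divisible by $2$, and in the second case this holds as soon as $x_0\notin\Z_p$.
\item[(b)] The ratio $\#(E_t(\Q_v)/2E_t(\Q_v))/\#E_t(\Q_v)[2]$ is $\frac12$ for $v=\infty$, is $2$ for $v=2$, and is $1$ otherwise \cite[Lemma 3.20]{BS}.
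\item[(c)] If $p$ is odd, $A\in\Z_p$, and $v_p(t)$ is negative and prime to $3$, then $E_t(\Q_p)/2E_t(\Q_p)=0$. This follows from (b), because $x^3+Ax+t$ is irreducible by its Newton polygon.
\end{enumerate}

If $E_t(\Q)[2]\neq0$ and $H_0(t)\le X$, then $t=-x_0^3-Ax_0$ with $H_0(x_0)\ll X^{1/3}$, and descent by $2$-isogeny gives $\#\Sel_2(E_t/\Q)\ll X^\eps$. These $t$ contribute $O(X^{2/3+\eps})$ Selmer elements in all. \emph{We omit them from all sums of Selmer groups below.}

\subsection{Measures and weights.}

Let $\omega_G$ be the invariant form on $G$ dual to the basis $x\partial_y,\ x\partial_x-2,\ y\partial_x$ of its Lie algebra, and let $\omega_Y:=dF/dI$. These forms define measures on local and adelic points. The group $G(\Z_p)$ has volume $1-p^{-2}$, and $[G]:=G(\Q)\backslash G(\A)$ has volume $2$. For a function $\Phi$ on local or adelic points we write $\Orb(\Phi,F):=\int_G\Phi(h^{-1}F)\,dh$.

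At $F_t$ we have $\omega_Y=\pm\frac13\,da\,db\,dc\,de$. The three Lie derivatives of $F_t$, together with $\partial_tF_t$, have $(a,b,c,e)$-coordinates
$$(1,0,3A,0),\quad(0,1,0,-2t),\quad(0,0,3,A),\quad(0,0,0,1).$$
So $(g,t)\mapsto gF_t$ pulls $\omega_Y$ back to $\pm\omega_G\wedge dt$. Each nonsingular $Y_t$ is a single geometric orbit, and therefore
\begin{equation}\label{jac}
\int_{Y(\Q_v)}\Phi=\int_{\Q_v}\sum_{F\in G(\Q_v)\backslash Y_t(\Q_v)}\frac{\Orb(\Phi,F)}{\#E_t(\Q_v)[2]}\,dt.
\end{equation}

For $T\ge3$ let $\Q_T:=\R\times\prod_{p\le T}\Q_p$. A \emph{box} in $\Q_T$ is the product of a compact interval and a compact open set.

\begin{lem}\label{weights}
Let $B\subseteq\Q_T$ be a finite union of boxes, and let $\rho>0$. Then there is a nonnegative $\Phi_T\in C_c^\infty(Y(\Q_T))$ such that $\int\Phi_T\le\vol(B)+\rho$, and such that $\Orb(\Phi_T,F)\ge1$ for all soluble $F\in Y^\circ(\Q_T)$ with $t(F)\in B$.
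\end{lem}

\begin{proof}
Let $\Sigma$ be the set of these $F$. By (a), some compact set $C$ meets every orbit in $\Sigma$. Let $U$ be a compact neighbourhood of the identity in $G(\Q_T)$, and let $0\le\chi\in C_c(Y(\Q_T))$ equal $1$ on $U^{-1}C$. Since $G$ acts properly on $Y^\circ$, the function $\Orb(\chi,\cdot)$ is finite and continuous there. On $\Sigma$ it is at least $\vol(U)$.

Put $\Phi_0:=\chi/\Orb(\chi,\cdot)$ on $\Sigma$ and $\Phi_0:=0$ elsewhere. Then $\Orb(\Phi_0,\cdot)=1$ on $\Sigma$, so $\int\Phi_0=\vol(B)$ by \eqref{jac} and (b). Solubility is locally constant on $Y^\circ$. Hence $\Phi_0$ is bounded, compactly supported, and continuous outside a closed null set. It therefore has smooth majorants with integral arbitrarily close to its own.
\end{proof}

Write $\E$ and $\Pr$ for expectation and probability as $h$ varies over $[G]$. For $\Phi\ge0$ on $Y(\A)$, unfolding and discarding the insoluble orbits gives
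\begin{equation}\label{unfold}
\sum_t\ \sum_{0\ne[F]\in\Sel_2(E_t/\Q)}\Orb(\Phi,F)\le2\,\E\sum_{F\in Y(\Q)^{\nt}}\Phi(h^{-1}F).
\end{equation}

Finally, give $\X:=\SO_V(\Q)\backslash\SO_V(\A)$ its invariant probability measure. For $\Phi\in C_c^\infty(Y(\A))$ put $\Theta_\Phi(g):=\sum_{F\in Y(\Q)}\Phi(g^{-1}F)$. The mean value formula of Siegel and Weil \cite[Chapter IV]{Weil} says that
\begin{equation}\label{siegel}
\int_\X\Theta_\Phi=\int_{Y(\A)}\Phi.
\end{equation}
Indeed, the rational and the adelic points of $Y$ each form one orbit by Witt's theorem, and both $\SO_V$ and the stabilizer $\SO_4$ have Tamagawa number $2$. For $p\ge5$ and $A\in\Z_p^\times$ the volume of $Y(\Z_p)$ is $1\pm p^{-2}$.

\section{Proof of Theorem \ref{main}.}

\subsection{Reduction to point counting.}

For an integer $s\ge1$ let $g_s\in\SO_V(\Q)$ be the map
$$(a,b,c,d,e)\mapsto(sa,b,c,d,e/s),$$
so that $L_s=g_sV(\Z)$. Let $\g_s\in\SO_V(\A)$ equal $g_s$ at the primes dividing $s$ and the identity elsewhere. Let $K_s\subseteq G(\widehat\Z)$ and $\Gamma_s\subseteq\SL_2(\Z)$ consist of the matrices with upper right entry divisible by $s$. Both have index $\psi(s)$. The group $K_s$ preserves $\widehat L_s:=L_s\otimes\widehat\Z=\g_sV(\widehat\Z)$, as one sees on monomials.

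Fix $\SO_2(\R)$-invariant Euclidean norms on the spaces of real binary forms. For $h\in G(\A)$ and $R\ge1$ let
$$N_s(h,R):=\#\{F\in V(\Q)^{\nt}: h_{\mathrm{fin}}^{-1}F\in\widehat L_s,\ \|h_\infty^{-1}F\|\le R\}.$$

A point of $\X$ represented by $g$ determines the lattice $V(\Q)\cap g_{\mathrm{fin}}V(\widehat\Z)$, with the norm $F\mapsto\|g_\infty^{-1}F\|$. Let $\lambda_1\le\dots\le\lambda_5$ be its successive minima, and put
$$\alpha(g):=(\lambda_1\lambda_2)^{-1}.$$
This is a proper function on $\X$. The theorem rests on three estimates.

\begin{lem}[The bulk estimate.]\label{bulk}
There is a $\kappa>0$ such that, for all $s\ge1$ and $\Psi\in C_c^\infty(\X)$,
$$\E\,\Psi(h\g_s)=\int_\X\Psi+O\left(s^{-\kappa}\mathcal S(\Psi)\right).$$
\end{lem}

Here $\mathcal S$ is the adelic Sobolev norm of \cite[Appendix A]{EMMV}. It is finite on $C_c^\infty(\X)$. On functions invariant under the stabilizer of $V(\widehat\Z)$, it is bounded by an archimedean $L^2$-Sobolev norm of fixed order, weighted by a fixed power of $\alpha$.

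\begin{lem}[The tail estimate.]\label{tail}
There are $\delta\in(0,\frac16)$ and numbers $\mathcal E_s\ge0$ with $\sum_{s\le S}\mathcal E_s\ll S^{1-\delta}$ such that, for all $s,R,Z\ge1$,
$$\E\left[N_s(h,R)\,\mathbf 1_{\alpha(h\g_s)>Z}\right]\ll R^{11/2}(Z^{-1}+\mathcal E_s),\qquad \E\,N_s(h,R)\ll R^{11/2}(1+\mathcal E_s).$$
\end{lem}

\begin{lem}[The uniformity estimate.]\label{unif}
Let $\mathcal B$ be a set of at most $\rho X$ positive integers. Then the sum of $\#\Sel_2(E_t/\Q)$ over the $t$ with $H_0(t)\le X$ and denominator in $\mathcal B$ is
$$\ll\rho^{1/20}X^2+X^{2-\delta/2}.$$
\end{lem}

\subsection{The main term.}

\begin{proof}[Proof of Theorem \ref{main} assuming Lemmas \ref{bulk}, \ref{tail} and \ref{unif}.]
Fix $C$ with $H_0\le CH$. Note that $\#\{t:H(t)\le X\}\sim\frac{12}{\pi^2}X^2$. Let $0<\rho<1$.

For a parameter $T$, write $m(t)$ for the largest divisor of the denominator of $t$ that has no prime factor $\le T$. Choose $T\geq 3$ so large that:
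\begin{itemize}
\item $A\in\Z_p^\times$ and $\sigma\in\GL_2(\Z_p)$ for all $p>T$;
\item $\prod_{p>T}(1+p^{-2})(1-p^{-2})^{-1}\le1+\rho$;
\item outside a set of denominators of upper density at most $\rho$, the integer $m=m(t)$ is squarefree and satisfies $\psi(m)\le(1+\rho)\varphi(m)$.
\end{itemize}
The third choice is possible because $\sum_{p>T}p^{-2}\to0$.

The reciprocals of the $T$-smooth integers have a finite sum. So we may next choose $M$ such that, for large $X$, at most $\rho X$ denominators up to $CX$ have $m<X/M$.

Call $m$ \emph{good} if it is squarefree, has no prime factor $\le T$, and satisfies
$$\psi(m)\le(1+\rho)\varphi(m),\qquad X/M\le m\le CX.$$
By Lemma \ref{unif}, the $t$ with $H(t)\le X$ and $m(t)$ not good contribute $O(\rho^{1/20}X^2)+o(X^2)$ Selmer elements.

We have $H(t)=m(t)H_T(t)$, where $H_T$ is the function on $\Q_T$ given by
$$H_T(t):=\prod_{v=\infty\text{ or }v\le T}\max\left(|\sigma_{11}t+\sigma_{12}|_v,\ |\sigma_{21}t+\sigma_{22}|_v\right).$$
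Each factor is positive and proper. The real factor is convex and the others are locally constant. Hence the sublevel sets of $H_T$ are finite unions of boxes.

For good $m$, let $B_m\subseteq\Q_T$ be the set where $H_T$ is at most the least integral power of $1+\rho$ exceeding $X/m$. The $B_m$ range over a finite collection that does not depend on $X$. Put
$$\mathcal T_m:=\{t\in\Q\cap B_m:m(t)=m\}.$$
This set contains every $t$ with $m(t)=m$ and $H(t)\le X$, and all its elements have $H(t)\le(1+\rho)X$. For $k\mid m$, the set $B_m$ contains $k\vol(B_m)+O_\rho(1)$ points of $k^{-1}\Z[1/T!]$. By M\"obius inversion,
\begin{equation}\label{count}
\#\mathcal T_m=\varphi(m)\vol(B_m)+O_\rho(2^{\omega(m)}).
\end{equation}

Choose $\Phi_T$ for $B_m$ by Lemma \ref{weights}, and let $\Phi:=\Phi_T\otimes\bigotimes_{p>T}\mathbf 1_{Y(\Z_p)}$. Only finitely many functions $\Phi$ occur. We will apply \eqref{unfold} to the translate $\Phi(\g_m^{-1}\,\cdot\,)$.

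Let $F$ represent a Selmer element of $E_t$ with $t\in\mathcal T_m$. At a prime $p>T$ not dividing $m$, its orbit meets $Y(\Z_p)$, by (a). At a prime $p\mid m$, its orbit contains $F_t\in L_m\otimes\Z_p$, by (c). Since $K_m$ preserves $\widehat L_m$, the orbital integral at $F$ is at least $\psi(m)^{-1}\prod_{p>T}(1-p^{-2})$. Therefore
\begin{equation}\label{tocount}
\sum_{t\in\mathcal T_m}\left(\#\Sel_2(E_t/\Q)-1\right)\le\frac{2\psi(m)}{\prod_{p>T}(1-p^{-2})}\ \E\sum_{F\in Y(\Q)^{\nt}}\Phi(\g_m^{-1}h^{-1}F).
\end{equation}

Let $Z\ge1$, and choose $\chi\in C_c^\infty(\X)$ with $0\le\chi\le1$ and $\chi=1$ on $\{\alpha\le Z\}$. When $\alpha(h\g_m)\le Z$, the sum over $F$ is at most $(\chi\Theta_\Phi)(h\g_m)$. For every $h$ it is $\ll_\rho N_m(h,R)$ for some $R\ll_\rho1$, as we see by multiplying $F$ by a common denominator for the support of $\Phi$. So Lemmas \ref{bulk} and \ref{tail}, together with \eqref{siegel}, bound the expectation in \eqref{tocount} by
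$$(\vol(B_m)+\rho)\prod_{p>T}(1+p^{-2})+O_{\rho,Z}(m^{-\kappa})+O_\rho(Z^{-1}+\mathcal E_m).$$

Now sum over good $m$, using \eqref{count} and $\psi(m)\le(1+\rho)\varphi(m)$. The number of nonzero Selmer elements belonging to good $m$ is at most
$$2(1+\rho)^2\,\#\{t:H(t)\le(1+\rho)X\}+O(\rho X^2)+O_\rho(X^2/Z)+o_{\rho,Z}(X^2).$$
Let $X\to\infty$, then $Z\to\infty$, and then $\rho\to0$. The nonzero elements contribute at most $2$ to the average, and the zero elements contribute $1$.
\end{proof}

\subsection{The uniformity estimate.}

\begin{proof}[Proof of Lemma \ref{unif} assuming Lemma \ref{tail}.]
Let $n$ be the denominator of $A$. Let $t$ have denominator $s$ and $H_0(t)\le X$, so that $|t|\le X/s$. Let $\Sel'(t)\subseteq\Sel_2(E_t/\Q)$ be the subgroup of classes that are trivial at $\infty$ and at all $p\mid2ns$. By (b) and (c) its index is $\ll4^{\omega_3(s)}$, where $\omega_3(s):=\#\{p:p^3\mid s\}$.

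Let $F$ represent an element of $\Sel'(t)$, and put $\tau:=(X/s)^{1/3}\ge1$. The orbit of $F$ meets $V(\Z_p)$ if $p\nmid2ns$. It contains $F_t\in n^{-1}L_s$ if $p\mid2ns$. Over $\R$ it contains
$$\tau x^3y+A\tau^{-1}xy^3+t\tau^{-2}y^4,$$
which has norm $O(\tau)$. So, for a suitable constant $C_1$, the indicator function of $n^{-1}\widehat L_s\times\{\|\cdot\|\le C_1\tau\}$ has orbital integral $\gg1/\psi(s)$ at $F$.

By \eqref{unfold} and Lemma \ref{tail}, summing over the $t$ of denominator $s$,
$$\sum_t\#\Sel'(t)\ll X+\psi(s)\,\E\,N_s(h,nC_1\tau)\ll\psi(s)(X/s)^{11/6}(1+\mathcal E_s).$$
Thus, with $\beta(s):=4^{\omega_3(s)}\psi(s)/s$, the sum in the lemma is
$$\ll X\sum_{s\in\mathcal B,\ s\le X}\beta(s)(X/s)^{5/6}(1+\mathcal E_s).$$

The terms involving $\mathcal E_s$ contribute $O(X^{2-\delta+\eps})$, since $\beta(s)\ll s^\eps$ and $\delta<\frac16$. For the others, note that $\beta$ is multiplicative and bounded on prime powers, with $\beta(p)=\beta(p^2)=1+p^{-1}$. Hence $\sum_{s\le X}\beta(s)^{20}\ll X$, and H\"older's inequality gives
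$$\sum_{s\in\mathcal B,\ s\le X}\beta(s)(X/s)^{5/6}\ll(\rho X)^{1/20}X^{1/20}\Big(\sum_{s\le X}(X/s)^{25/27}\Big)^{9/10}\ll\rho^{1/20}X.\qedhere$$
\end{proof}

\subsection{Point counting in the bulk.}

Let $\iota:\SL_2\to G\subseteq\SO_V$ be the natural map. Its image is a maximal proper algebraic subgroup. Indeed $\mathfrak{so}_V=\mathrm{Sym}^2\oplus\mathrm{Sym}^6$ as a representation of $G$, and $G$ is its own normalizer, by Schur's lemma and the absence of outer automorphisms.

We may therefore apply \cite[Theorem 1.5]{EMMV}, which in this case says the following. Let $\Omega$ be the product of a bounded open neighbourhood of the identity in $\SO_V(\R)$ with the stabilizer of $V(\widehat\Z)$. For $g\in\SO_V(\A)$, let $\mu(g)$ be the Haar measure of $\{h_1\in\SL_2(\A):g^{-1}\iota(h_1)g\in\Omega\}$. Then, for some $\kappa_0>0$ and all $\Psi\in C_c^\infty(\X)$,
\begin{equation}\label{emmv}
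\int_{\SL_2(\Q)\backslash\SL_2(\A)}\Psi(\iota(h_1)g)\,dh_1=\pi^+\Psi(g)+O\left(\mu(g)^{\kappa_0}\mathcal S(\Psi)\right).
\end{equation}
Here $dh_1$ is the invariant probability measure, and $\pi^+\Psi(g)$ is the average of $\Psi$ over the orbit of $g$ under the image $\SO_V(\A)^+$ of the adelic spin group.

\begin{proof}[Proof of Lemma \ref{bulk}.]
Take $g=h\g_s$ in \eqref{emmv} and average over $h\in[G]$. The left side becomes $\E\,\Psi(h\g_s)$, by uniqueness of the invariant probability measure on $[G]$.

The spinor norm identifies $\X/\SO_V(\A)^+$ with the compact group $\A^\times/\Q^\times\A^{\times2}$, and $\pi^+\Psi$ is a function on this group. The element $\mathrm{diag}(z,1)\in G$ acts on $V$ with eigenvalues $z^2,z,1,z^{-1},z^{-2}$, so its spinor norm is $z$ modulo squares. Hence $[G]$ surjects onto this group, and $\E\,\pi^+\Psi(h\g_s)=\int_\X\Psi$.

It remains to bound $\mu(h\g_s)$. Conjugation by $h$ preserves Haar measure on $\SL_2(\A)$. So $\mu(h\g_s)$ is a constant times the volume of the stabilizer of $\widehat L_s$ in $\SL_2(\A_{\mathrm{fin}})$.

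We claim that the operator
$$z_1\,x\partial_y+z_2\,(x\partial_x-2)+z_3\,y\partial_x$$
preserves $L_s\otimes\Z_p$ if and only if $z_1\in s\Z_p$ and $z_2,z_3\in\Z_p$. Necessity follows by applying it to $x^3y$ and $x^2y^2$, and sufficiency is checked on monomials. These operators form the image in $\mathfrak{pgl}_2(\Q_p)$ of the Eichler order $\mathcal O\subseteq M_2(\Z_p)$ of matrices with upper right entry in $s\Z_p$. We recover $\mathcal O$ from its image as the set of lifts with integral characteristic polynomial.

The stabilizer of $L_s\otimes\Z_p$ therefore normalizes $\mathcal O$. So it contains $\SL_2(\Q_p)\cap\mathcal O$ with index at most $2$, and with index $1$ if $p\nmid s$. Thus
$$\mu(h\g_s)\ll2^{\omega(s)}/\psi(s)\ll s^{-1/2}.\qedhere$$
\end{proof}

\subsection{Point counting in the tail.}

Since $\det K_s$ is surjective, we have $[G]/K_s=\Gamma_s\backslash\SL_2(\R)/\{\pm1\}$. All the functions in this subsection are $K_s$-invariant, so we now regard $\E$ and $\Pr$ as taken over $h\in\Gamma_s\backslash\SL_2(\R)$. For a binary form $f$ write $\|f\|_h:=\|h^{-1}f\|$, and write $\covol_h$ for covolumes in this norm. The lattice attached to $h\g_s$ is $L_s$ with the norm $\|\cdot\|_h$.

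\paragraph{Reduction theory.}
We have $\SO_V(\A)=\SO_V(\Q)\cdot D^+\cdot\Omega'$, where $\Omega'$ is compact and $D^+$ consists of the real diagonal elements whose inverses multiply $y^4,xy^3,x^2y^2,x^3y,x^4$ by
$$l_1,\ l_2,\ 1,\ l_2^{-1},\ l_1^{-1}\qquad(0<l_1\le l_2\le1).$$
These five numbers are comparable to the successive minima. On a Siegel set the Haar measure has torus part $l_1^3l_2\,d^\times l_1\,d^\times l_2$. Hence
\begin{equation}\label{haar}
\vol\{\alpha>U\}\ll U^{-2}.
\end{equation}

The same decomposition gives vectors $\mathbf e_1,\mathbf e_2\in L_s$ spanning an isotropic plane $\Pi$, with
$$\|\mathbf e_i\|_h\asymp\lambda_i,\qquad\covol_h(L_s\cap\Pi)\asymp\alpha^{-1}.$$
Finally, a ball of radius $R$ contains $\ll\prod_i\max(1,R/\lambda_i)$ lattice points, so for $R\ge1$
\begin{equation}\label{trivial}
N_s(h,R)\ll R^3\alpha\max(1,R\lambda_1)\max(1,R\lambda_2)\ll R^5\alpha.
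\end{equation}

\paragraph{Binary cubic forms.}
Let $W$ be the space of forms $f=f_0x^3+f_1x^2y+f_2xy^2+f_3y^3$, with the invariant symplectic form
$$[f,f']:=3f_0f'_3-f_1f'_2+f_2f'_1-3f_3f'_0.$$
The Jacobian $\Jac(f\wedge f'):=f_xf'_y-f_yf'_x$ identifies the kernel of $[\,,]$ on $\wedge^2W$ with $V$. It identifies the Pl\"ucker form with a multiple of $I$, which is the unique invariant quadratic form. This is the usual isomorphism $\mathrm{PGSp}(W)\cong\SO_V$: a similitude $\tilde g$ with multiplier $\nu$ acts on $V$ by $g:=\nu^{-1}\wedge^2\tilde g$.

Lagrangian planes of $W$ correspond to isotropic lines of $V$. Lines $\Q f\subseteq W$ correspond to isotropic planes $\Pi_f:=\Jac(f\wedge f^\perp)$. Direct calculation gives
$$\Pi_{y^3}=\Q y^4+\Q xy^3,\qquad\Pi_{xy^2}=\Q y^4+\Q x^3y.$$
So $\ell^4\in\Pi_f$ whenever $\ell^2\mid f$, and $\Pi_{\ell^3}$ consists of the multiples of $\ell^3$. The cubic forms divisible by $\ell^2$ make up the Lagrangian plane corresponding to $\Q\ell^4$.

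The similitude $\tilde g_s:=\mathrm{diag}(s,s,1,1)$ has multiplier $s$ and induces $g_s$. Put
$$\Lambda_s:=\tilde g_sW(\Z)=\{f\in W(\Z):y^2\mid f\bmod s\}.$$
Let $f\in\Lambda_s$ be primitive. Let $P\subseteq W(\Q)$ be a Lagrangian plane, and let $Q\in L_s$ be primitive on the corresponding line. Then
\begin{equation}\label{dict}
\covol_h(L_s\cap\Pi_f)\asymp s^{-1}\|f\|_h^2,\qquad\covol_h(\Lambda_s\cap P)\asymp s\|Q\|_h.
\end{equation}

To see this, let $q:\mathrm{Sym}^2W\to\wedge^2V$ be the isomorphism of adjoint representations, so that $q(f^2)$ spans $\wedge^2\Pi_f$. The maps $q$ and $\Jac$ are $\SL_2$-equivariant isomorphisms over $\Q$, and so preserve primitivity up to bounded factors. This proves \eqref{dict} for $s=1$. The general case follows from $q\circ\tilde g_s=s\,g_s\circ q$ and $\Jac\circ\tilde g_s=s\,g_s\circ\Jac$.

The next two lemmas bound the probability of a short cubic form. Write $D(f)$ for the discriminant of $f$.

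\begin{lem}\label{nondeg}
Let $1\le S$ and $0<r\ll S^{1/2}$. Then:
$$\sum_{S\le s<2S}\Pr\left(\text{some }f\in\Lambda_s\text{ has }D(f)\ne0\text{ and }\|f\|_h\le r\right)\ll S^{-1+\eps}r^4.$$
\end{lem}

\begin{proof}
Let $f\in W(\Z)$ have $D:=D(f)\ne0$. We first note that
\begin{equation}\label{volume}
\vol\{h\in\SL_2(\R):\|f\|_h\le r\}\ll r^2|D|^{-1/2},
\end{equation}
and that this set is empty unless $|D|\ll r^4$. By scaling we may take $f$ to be one of finitely many real forms of discriminant $\pm1$. No rotation of such a form has $f_0=f_1=0$, so the Cartan decomposition gives $\|f\|_h\gg\|h\|$. The set $\{\|h\|\le r\}$ has volume $O(r^2)$, which proves \eqref{volume}.

Let $\nu(f,s)$ be the number of points $\ell\in\PP^1(\Z/s)$ with $\ell^2\mid f\bmod s$. It vanishes unless $s\mid D$. Unfolding and using \eqref{volume}, the probability in the lemma is
\begin{equation}\label{orbits}
\ll\frac{r^2}{s}\sum_{\substack{f\in\SL_2(\Z)\backslash W(\Z)\\0<|D|\ll r^4}}\frac{\nu(f,s)}{|D|^{1/2}}.
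\end{equation}

We claim that $\nu(f,p^k)\ll p^{\lfloor v_p(D)/4\rfloor}$, with an absolute constant. If $p^k\mid f$, this is clear. If $f=p^if^*$ with $i<k$, then $\nu(f,p^k)=p^i\nu(f^*,p^{k-i})$ and $v_p(D)=4i+v_p(D(f^*))$. So we may assume that $p\nmid f$ and, after a change of variables, that $p^k\mid f_0,f_1$.

The double root modulo $p$ is then unique. Every double root modulo $p^k$ is $y-zx$ for some $z$ with
$$2f_2z+3f_3z^2\equiv0\pmod{p^k}.$$
This quadratic has discriminant $4f_2^2$, and its content divides $6$ in $\Z_p$. So it has $O(p^j)$ roots, where $j:=\min(v_p(f_2),\lfloor k/2\rfloor)$. On the other hand
$$D=f_1^2f_2^2-4f_0f_2^3-4f_1^3f_3-27f_0^2f_3^2+18f_0f_1f_2f_3$$
has valuation at least $\min(2k,k+3j)\ge4j$. This proves the claim.

By the Delone--Faddeev correspondence, the $\GL_2(\Z)$-class of $f$ is an order in an \'etale cubic algebra $K$. If $n$ is its index in the maximal order, then $D=n^2D_K$. Since $v_p(D_K)\le3$ for $p\ne3$ and $v_3(D_K)\le5$, the claim gives $\nu(f,s)\ll s^\eps n$. By the divisor bound, the sum of \eqref{orbits} over $s$ is therefore
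$$\ll S^{-1+\eps}r^2\sum_{|D_K|\ll r^4}|D_K|^{-1/2}\,\#\{\text{orders in }K\text{ of index}\ll r^2|D_K|^{-1/2}\}.$$

By Datskovsky--Wright \cite{DW}, the orders in $K$, counted by index, have Dirichlet series
$$\frac{\zeta_K(z)}{\zeta_K(2z)}\,\zeta(2z)\,\zeta(3z-1).$$
At $z=1+\eps$ this is bounded uniformly in $K$. So there are $O(N^{1+\eps})$ orders of index at most $N$. By Davenport--Heilbronn \cite{DH}, there are $O(N)$ \'etale cubic algebras with $|D_K|\le N$. Our sum is thus
$$\ll S^{-1+\eps}r^4\sum_{|D_K|\ll r^4}|D_K|^{-1}\ll S^{-1+\eps}r^4,$$
after adjusting $\eps$.
\end{proof}

Fix $c_0>0$ such that $|\langle F,F'\rangle|\le c_0^{-1}\|F\|\,\|F'\|$ on $V(\R)$. The pairing is integral on $L_s$. Hence
\begin{equation}\label{perp}
F,F'\in L_s,\quad\|F\|_h\le R,\quad\|F'\|_h<c_0/R\quad\Longrightarrow\quad\langle F,F'\rangle=0.
\end{equation}
For a primitive integral linear form $\ell$, let $Q_\ell$ be the primitive vector of $L_s$ in $\Q_{>0}\,\ell^4$. Call $\ell$ \emph{admissible} (for $h$ and $R$) if $\|Q_\ell\|_h\ge c_0/R$. By \eqref{root} and \eqref{perp}, if $N_s(h,R)>0$ then every $\ell$ is admissible. This is where nontriviality is used.

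\begin{lem}\label{deg}
Let $s,R\ge1$ and $r>0$.
\begin{enumerate}
\item[(i)] The probability that there are an admissible $\ell$ and an $f\in\Lambda_s$ with $\ell^2\mid f$, $\ell^3\nmid f$ and $\|f\|_h^2\le sr^2$ is $\ll r^2R^{1/2}s^{-1/6+\eps}$.
\item[(ii)] The probability that there are an admissible $\ell$ and an $F\in L_s$ with $\ell^3\mid F$, $\ell^4\nmid F$ and $\|F\|_h\le r$ is $\ll r^2Rs^\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\ell=\ell_1x+\ell_2y$, and put $w:=\gcd(\ell_1,s)$ and $\xi:=\|\ell\|_h$. The integer $w$ depends only on the $\Gamma_s$-orbit of $\ell$. Write $Q_\ell=\theta\ell^4$, and let $\theta'\ell^3$ be primitive in $\Lambda_s$, with $\theta'>0$. Then
\begin{equation}\label{theta}
\theta\asymp\frac{s}{w\gcd(s,w^3)},\qquad\theta'\gg\frac{s}{\gcd(s,w^2)}.
\end{equation}
Indeed, let $k=v_p(s)$ and $j=v_p(w)$. The conditions for $\theta\ell^4$ to lie in $L_s$ amount to $v_p(\theta)\ge\max(k-4j,-j)$, up to a bounded error at $p=2$. The conditions for $\theta'\ell^3$ to lie in $\Lambda_s$ force $\theta'\in\Z$ and $s\mid3\theta'\ell_1^2$. Note that admissibility implies $\xi\gg\xi_0:=(R\theta)^{-1/4}$.

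In case (i), let $M_\ell$ be the lattice of multiples of $\ell^2$ in $\Lambda_s$. In case (ii), let it be the lattice of multiples of $\ell^3$ in $L_s$. By \eqref{dict}, its covolume is $\asymp s\theta\xi^4$ in the first case and $\asymp\theta'^2\xi^6/s$ in the second.

The stabilizer $U_\ell\subseteq\SL_2(\R)$ of $\ell$ acts on $M_\ell\otimes\R$ by nontrivial shears along the line spanned by the power of $\ell$. We are counting points of $M_\ell$ off this line. They lie on parallel lines, and as we go once around $(\Gamma_s\cap U_\ell)\backslash U_\ell$, each of these is translated through a nonzero whole number of its periods. So the average number of such points in a disc of radius $r'$ about the origin is $O(r'^2/\covol_h(M_\ell))$.

We bound each probability by the expected number of pairs $(\ell,f)$ or $(\ell,F)$, and unfold over the $\Gamma_s$-orbits of $\ell$. The cusps with a given $w$ have total width at most $[\Gamma_w:\Gamma_s]\le\psi(s)/w$. The quotient $U_\ell\backslash\SL_2(\R)$ is the punctured plane of vectors $h^{-1}\ell$, with radial measure $\xi\,d\xi$. So in case (i) the probability is
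$$\ll\sum_{w\mid s}\frac1w\int_{\xi\gg\xi_0}\frac{sr^2}{s\theta\xi^4}\,\xi\,d\xi\ll r^2R^{1/2}\sum_{w\mid s}\frac1{w\theta^{1/2}}.$$
By \eqref{theta} we have $\theta\gg\max(w^{-1},sw^{-4})$. Each summand is thus $\ll\min(w^{-1/2},ws^{-1/2})\le s^{-1/6}$.

In case (ii) the probability is
$$\ll\sum_{w\mid s}\frac1w\int_{\xi\gg\xi_0}\frac{sr^2}{\theta'^2\xi^6}\,\xi\,d\xi\ll r^2R\sum_{w\mid s}\frac{s\theta}{w\theta'^2}\ll r^2R\sum_{w\mid s}\frac{\gcd(s,w^2)^2}{w^2\gcd(s,w^3)},$$
and each summand on the right is at most $1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tail}.]
The second bound follows from the first with $Z=1$, together with \eqref{trivial}. We prove the first.

For $U\ge1$, convolve the indicator function of $\{U/2<\alpha\le4U\}$ with a fixed bump function of integral $1$ supported near the identity of $\SO_V(\R)$. The result $\Psi$ majorizes the indicator function of $\{U<\alpha\le2U\}$. It has $\int_\X\Psi\ll U^{-2}$ by \eqref{haar}, and $\mathcal S(\Psi)\ll U^{C_2}$ for a constant $C_2>0$. Put $\eta:=\min\left(\frac12,\frac{\kappa}{C_2+2}\right)$. By Lemma \ref{bulk},
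$$\Pr(U<\alpha\le2U)\ll U^{-2}\qquad(1\le U\le s^\eta).$$
By \eqref{trivial} and dyadic summation, the range $Z<\alpha\le s^\eta$ contributes $O(R^5/Z)$.

Now suppose that $\alpha>s^\eta$ and $N_s(h,R)>0$. Write $\Pi=\Pi_f$ with $f\in\Lambda_s$ primitive. By \eqref{dict},
$$\|f\|_h^2\asymp s/\alpha.$$
There are four cases.

\emph{Case 1: $\|\mathbf e_1\|_h\ge c_0/R$.} Then $N_s(h,R)\ll R^5$ by \eqref{trivial}, and $s^\eta<\alpha\ll R^2$. The contribution is $\ll R^{11/2}s^{-\eta/4}$.

\emph{Case 2: $D(f)\ne0$.} Let $P_s(U)$ be the probability in Lemma \ref{nondeg} with $r^2=C_3s/U$, for a large constant $C_3$. By \eqref{trivial} the contribution is $\ll R^5\mathcal E'_s$, where
$$\mathcal E'_s:=\sum_{U=2^j\ge s^\eta/2}U\,P_s(U).$$
Lemma \ref{nondeg} gives $\sum_{S\le s<2S}P_s(U)\ll S^{1+\eps}U^{-2}$. Hence $\sum_{s\le S}\mathcal E'_s\ll S^{1-\eta+\eps}$.

In the remaining cases $\|\mathbf e_1\|_h<c_0/R$, and $\ell^2\mid f$ for some primitive integral $\ell$. Since $\ell$ is admissible, $\mathbf e_1\notin\Q\ell^4$. Moreover $\|\mathbf e_2\|_h\ge c_0/R$. For otherwise, by \eqref{perp}, every form counted by $N_s(h,R)$ would be orthogonal to $\Pi\ni\ell^4$, contrary to \eqref{root}. So \eqref{trivial} gives
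$$N_s(h,R)\ll R^4/\lambda_1\ll R^4\alpha.$$

\emph{Case 3: $f=\ell^2\ell'$ with $\ell'\notin\Q\ell$.} Here $\ell'$ is integral, so $\|\ell\|_h\|\ell'\|_h\gg1$. Admissibility and $\theta\ll s$ then give
$$\|f\|_h\gg\|\ell\|_h\gg(Rs)^{-1/4}.$$
Thus $\alpha$ lies in one of $O(\log2Rs)$ dyadic ranges. By Lemma \ref{deg}(i), the range $\alpha\asymp U$ has probability $\ll U^{-1}R^{1/2}s^{-1/6+\eps}$. The contribution is
$$\ll R^{9/2}s^{-1/6+\eps}\log2Rs\ll R^5s^{-1/7}.$$

\emph{Case 4: $f\in\Q\ell^3$.} Then $\mathbf e_1\in\Pi_{\ell^3}$ is divisible by $\ell^3$ but not by $\ell^4$. Also $\lambda_1\le\alpha^{-1/2}<s^{-\eta/2}$. By Lemma \ref{deg}(ii), the range $\lambda_1\asymp r$ contributes $\ll R^4r^{-1}\cdot r^2Rs^\eps$. Summing over dyadic $r\ll s^{-\eta/2}$ gives $O(R^5s^{-\eta/4})$.

The lemma follows with $\mathcal E_s:=\mathcal E'_s+s^{-\eta/4}+s^{-1/7}$ and $\delta:=\eta/4$.
\end{proof}

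This completes the proof of Theorem \ref{main}.

\section{Proof of Corollary \ref{cor}.}

Helfgott \cite[Main Theorem 2 and \S2.2]{Hel} shows that the root numbers of the fibres of an elliptic surface over $\PP^1_\Q$ average to zero when the parameter is ordered by height, provided that the places of multiplicative reduction have total degree $1$, $2$ or $3$ and every place of bad reduction has degree at most $6$. For our surface the bad places are $\infty$ and the zeroes of $4A^3+27t^2$, and exactly the latter are multiplicative. So his theorem applies, in any coordinate.

By Monsky's theorem \cite{Mon}, the root number determines the parity of the $2^\infty$-Selmer corank. When $E_t(\Q)[2]=0$, which holds for almost all $t$, this corank is at most $\dim\Sel_2(E_t/\Q)$ and has the same parity, by the Cassels--Tate pairing. Hence the dimension is even for half of all $t$ and odd for the other half.

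Let $p_i$ be the proportion of $t$ with $H(t)\le X$ for which the dimension is $i$. Theorem \ref{main} gives
$$p_0+4\left(\tfrac12-p_0\right)+2p_1+8\left(\tfrac12-p_1\right)\le3+o(1).$$
That is, $p_0+2p_1\ge1-o(1)$. Since $p_0,p_1\le\frac12+o(1)$, it follows that
$$p_0+p_1\ge\tfrac12-o(1),\qquad p_1\ge\tfrac14-o(1).$$
The first inequality gives the first assertion. The second gives the second, because dimension one and $E_t(\Q)[2]=0$ force corank one.\qed

\renewcommand{\refname}{References.}
\end{document}
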